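# Sharp discrepancy of random points for 3D convex sets by iterated hypercubes of plates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast the empirical measure converges uniformly over convex sets in dimension three, the one dimension in which the rate was unknown. For $n$ independent uniform points in the unit cube, the isotropic discrepancy has exact order $n^{-1/2}(\log n)^{3/4}$, in mean and almost surely. The known exponents of the logarithm were $1/2-o(1)$ from below, due to Dudley (1982), and $1$ from above. The same rate holds for all log-concave densities on $\mathbb R^3$ with absolute constants, and for Dudley's borderline classes of smooth sets in every dimension. The method also shows that bounded Lipschitz convex least squares in dimension four has worst-case risk of exact order $(\log n/n)^{1/2}$, and so is not minimax optimal.

**Key words.** isotropic discrepancy, convex sets, empirical processes, anisotropic scaling, embedded hypercubes, convex regression

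**AMS subject classifications.** Primary: 60F15, 11K38. Secondary: 52A22, 41A46, 62G08.

## 1. Introduction

How well a finite sample represents its distribution is a basic question in statistics, numerical integration and learning theory. The answer depends on the family of test sets. Half-spaces and boxes have finitely many parameters, and their empirical frequencies converge uniformly at the rate $n^{-1/2}$. Sets with curved boundaries can behave differently, because the boundary can be bent at many places at once to include clusters of points and avoid gaps.

For independent points $X_1,X_2,\dots$ with law $P$ and a class $\mathcal A$ of sets, put
$$\Delta_n(\mathcal A)=\sup_{A\in\mathcal A}\bigl|\#\{i\le n:X_i\in A\}-nP(A)\bigr|.$$
In the classical case, $P$ is uniform on $[0,1]^d$ and $\mathcal A$ consists of all convex sets. Then $\Delta_n/n$ is called the *isotropic discrepancy* [26].

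### 1.1. Dimension three

For $d\le2$, the mean of $\Delta_n$ has order $\sqrt n$; see Bolthausen [5] for the planar central limit theorem. For $d\ge4$, it has order $n^{(d-1)/(d+1)}$. Here the lower bound is Schmidt's [22], and the upper bound follows by chaining from Bronshtein's entropy estimate [7]; see [15].

The two regimes meet at $d=3$. Stute [24] proved $\Delta_n=O(\sqrt n(\log n)^{3/2})$ almost surely, and standard chaining lowers the exponent to $1$. Dudley [10] showed that a logarithm is necessary. To our knowledge, the best bounds have remained
$$\sqrt n\,(\log n)^{1/2}(\log\log n)^{-1/2-\delta}\ \lesssim\ \mathbb E\Delta_n\ \lesssim\ \sqrt n\,\log n\qquad(\delta>0).$$

Dudley's lower bound covers three borderline cases [10, 11]: lower layers in $\mathbb R^2$, convex sets in $\mathbb R^3$, and sets in $\mathbb R^d$ whose boundaries have $d-1$ bounded derivatives. The planar cases were solved in the 1980s [19, 21, 23]. We settle the others.

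### 1.2. The sharp rates

For convex sets in dimension three we prove
$$\mathbb E\Delta_n\asymp\sqrt n\,(\log n)^{3/4},\qquad \Delta_n/\mathbb E\Delta_n\to1\quad\text{almost surely}.$$
Thus neither earlier bound was sharp. The lower bound holds for every distribution with a nonzero absolutely continuous part. The smooth borderline classes have the same rate in all dimensions.

For convex *functions*, the critical dimension is four. Least squares over bounded Lipschitz convex functions attains the minimax risk $n^{-4/(d+4)}$ for $d\le3$, by the general theory in [4]. It fails to do so for $d\ge5$, by Kur, Gao, Guntuboyina and Sen [16]. For $d=4$ it was known to be optimal up to a logarithmic factor [2, 16]. We show that a factor is really lost, and that it is exactly $\sqrt{\log n}$.

### 1.3. Plates and hypercubes

Our starting point is the geometric idea in the work of Kutyniok, Lemvig and Lim [17] on sparse approximation of 3D cartoon-like functions. A $C^\alpha$ surface is resolved at scale $2^{-j}$ by about $4^j$ plates of size $2^{-j}\times2^{-j}\times2^{-\alpha j}$. These plates can be switched on and off independently, which embeds a hypercube in the class, in the sense of Donoho [8].

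A heuristic count shows the relevance to discrepancy. If we switch on the plates that hold too many sample points, we gain about
$$4^j\bigl(n2^{-(2+\alpha)j}\bigr)^{1/2}=\sqrt n\,2^{(2-\alpha)j/2}.$$
For $\alpha=2$, all $J\asymp\log n$ available scales contribute equally. They must, however, share the curvature of the surface. Thinning the plates at scale $j$ by a factor $a_j$ reduces the gain there to $\sqrt{na_j}$, and the true constraint turns out to be $\sum a_j^2\lesssim1$. The best total gain is then $\sqrt n\,J^{3/4}$.

For the lower bound, we iterate the hypercube construction across scales. For the upper bound, we show that *every* convex body obeys the square-sum constraint, including bodies with edges, corners and singular curvature.

### 1.4. Related approaches

The exponent $3/4$ first appeared in planar matching problems, in work of Shor [23], Leighton and Shor [19], and Rhee and Talagrand [21]. The amplitude $J^{-1/2}$ and the stopping rule in our lower bound follow Shor [23] and Ajtai, Komlós and Tusnády [1].

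Talagrand [25] derived the planar upper bounds from his ellipsoid theorem. Our Lemma 4.1 is a special case of that theorem, and our upper bound for smooth sets adapts his argument directly.

Convex functions do not lie in a ball of $H^2$, so they need a further step. Dudley [9] and Bronshtein [7] used parallel bodies to estimate entropy in the Hausdorff metric. We use the functional analogue, the Moreau envelope, and show that it does not decrease $L^2$ distances. Finally, the idea of testing least squares on a piecewise affine approximation of a paraboloid comes from [16].

### 1.5. Outline

Section 2 defines the model classes. Section 3 proves the lower bounds, and Section 4 constructs the approximations used for the upper bounds. The main theorems are stated in Section 5 and proved in Sections 6 and 7. Section 8 discusses extensions.

### 1.6. Notation

We write $Q_m=[0,1]^m$ and $|A|$ for Lebesgue measure. The tensor of derivatives of order $r$ is $D^rh$, its Euclidean norm is $|D^rh|$, and $\|h\|_{C^s}=\max_{r\le s}\sup|D^rh|$. Constants $c,C$, and those implied by $\lesssim$ and $\asymp$, may depend on the class, but not on the sample size, the scale or the member of the class. Our classes have jointly Borel parametrizations by Polish spaces, so all suprema are measurable on the completed probability space.

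## 2. The borderline model classes

**Definition 2.1.** Let $m\ge1$ be an integer and $\Lambda>0$.

1. $\mathcal K$ is the class of compact convex subsets of $\mathbb R^3$.
2. $\mathcal H_m(\Lambda)$ is the class of continuous $f:Q_m\to\mathbb R$ whose weak derivatives satisfy $|D^rf|\le\Lambda$ for $0\le r\le m$. The class of their subgraphs $\{(x,t)\in Q_{m+1}:t\le f(x)\}$ is $\mathcal S_m(\Lambda)$.
3. $\mathcal F_m(\Lambda)$ is the class of convex $\Lambda$-Lipschitz functions $f:Q_m\to[-\Lambda,\Lambda]$.

If $P$ has a density, allowing all convex sets does not change $\Delta_n(\mathcal K)$, since their boundaries are null sets.

We attach the smoothness index $s=m$ to $\mathcal H_m(\Lambda)$ and $s=2$ to $\mathcal F_m(\Lambda)$. By Kolmogorov and Tikhomirov [14] and Bronshtein [7], for every $j\ge0$,
$$\text{each of these classes splits into at most }\exp(C2^{jm})\text{ cells of }\|\cdot\|_\infty\text{-diameter at most }2^{-js}.\tag{2.1}$$

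For a Poisson process $\Pi$ with finite intensity measure $\mu$, let
$$\mathcal D(\mu)=\mathbb E\sup_{A\in\mathcal A}|\Pi(A)-\mu(A)|.$$
When $\mu$ is $\lambda$ times Lebesgue measure on the unit cube, we write $\mathcal D_\lambda(\mathcal A)$ for this quantity and $\nu=\Pi-\mu$. We have
$$|\mathcal D(nP)-\mathbb E\Delta_n|\le\sqrt n,\qquad \mathcal D(\mu)\le\mathcal D(\mu+\mu'),\qquad \mathcal D\Bigl(\sum_i\mu_i\Bigr)\le\sum_i\mathcal D(\mu_i).\tag{2.2}$$
For the first inequality, take the first $N$ sample points, where $N$ is an independent Poisson variable of mean $n$, and use $\mathbb E|N-n|\le\sqrt n$. The others follow by superposing independent processes and applying Jensen's inequality and the triangle inequality, respectively.

In the regression problem, the $X_i$ are uniform on $Q_4$ and the $\xi_i$ are standard normal, all independent. We put
$$G(g)=\sum_{i=1}^n\xi_i\,g(X_i).$$

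## 3. Lower bounds from embedded hypercubes

### 3.1. Iterated hypercubes

Fix integers $m,s,J\ge1$, $b\ge2$ and $j_0\ge0$, and a nonzero function $\varphi\ge0$ in $C_c^\infty((0,1)^m)$. Let $\mathcal I_j$ be the partition of $Q_m$ into $b^{jm}$ cubes of side $b^{-j}$. For $I\in\mathcal I_j$ with lowest corner $x_I$, put
$$\varphi_I(x)=b^{-js}\varphi\bigl(b^j(x-x_I)\bigr).$$
Let $a,\eta>0$. A cube $I$ is *free* for a function $h$ if $\sup_I|D^sh|\le\eta/2$. A *run* is a sequence
$$h_{j_0}=0,\qquad h_j=h_{j-1}+a\sum_{I\in\mathcal E_j}\varphi_I\qquad(j_0<j\le j_0+J),$$
where $\mathcal E_j\subset\mathcal I_j$ is any set of cubes that are free for $h_{j-1}$. Each step thus selects a vertex of a hypercube. The next lemma holds for every selection, so we may later select according to the sample.

**Lemma 3.1.** *Let $\eta,\theta\in(0,1)$. There is $c=c(m,s,\varphi,\eta,\theta)>0$ such that, for $a=cJ^{-1/2}$, every run satisfies the following for $j_0<j\le j_0+J$:*

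1. *$\|h_j\|_{C^s}\le\eta$ and $0\le h_j\le b^{-j_0s}$.*
2. *At most $\theta b^{jm}$ cubes of $\mathcal I_j$ fail to be free for $h_{j-1}$.*

*Proof.* The increment $g_j=h_j-h_{j-1}$ satisfies $|D^rg_j|\le Cab^{j(r-s)}$ for $0\le r\le s+1$. Summing geometric series gives
$$|D^rh_j|\le Cab^{-j_0(s-r)}\quad(r<s),\qquad |D^{s+1}h_{j-1}|\le Cab^j.$$
Hence, after enlarging $C$, the oscillation of $D^sh_{j-1}$ on each $I\in\mathcal I_j$ is at most $Ca$. Choose $c$ so that $Ca\le\eta/4$.

On a free cube, $|D^sh_j|\le\eta/2+Ca\le\eta$. On the other cubes, $h_j=h_{j-1}$. The first claim follows by induction.

The function $D^sg_j$ has mean zero on each $I\in\mathcal I_j$. The oscillation bound therefore gives $|\langle D^sh_{j-1},D^sg_j\rangle|\le C^2a^2$, and so
$$\|D^sh_j\|_2^2\le\|D^sh_{j-1}\|_2^2+3C^2a^2.$$
Thus $\|D^sh_j\|_2^2\le3C^2c^2$ throughout the run. On a cube that is not free, $|D^sh_{j-1}|\ge\eta/4$ everywhere. Such cubes have total volume at most $48C^2c^2/\eta^2$, which is at most $\theta$ for small $c$. ∎

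### 3.2. Sets

**Theorem 3.2.** *If $\mathcal A=\mathcal K$ or $\mathcal A=\mathcal S_m(\Lambda)$, then $\mathcal D_\lambda(\mathcal A)\gtrsim\sqrt\lambda\,(\log\lambda)^{3/4}$ for $\lambda\ge2$.*

The positions of the plates at one scale depend on the choices made at all coarser scales. We handle this dependence by taking $b$ so large that a union bound covers every possible coarse surface.

*Proof.* For bounded $\lambda$, a single set of positive volume suffices. So let $\lambda$ be large.

For $\mathcal K$, take $m=2$, $F(x)=\frac12-\frac18|x|^2$ and $\eta=\frac14$. For $\mathcal S_m(\Lambda)$, take $F=0$ and $\eta=\frac12\min\{\Lambda,1\}$. Apply Lemma 3.1 with $s=m$, $j_0=0$, $\theta=\frac12$ and
$$J=\Bigl\lfloor\frac{\log\lambda}{4m\log b}\Bigr\rfloor,$$
where $b$ is fixed below. For every $h$ occurring in a run, $0\le F+h\le1$, and
$$A_h=\{(x,t)\in Q_{m+1}:t\le F(x)+h(x)\}$$
belongs to $\mathcal A$. In the convex case this holds because $D^2F=-\frac14\mathrm{Id}$ and $|D^2h|\le\frac14$.

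Put $M_j=b^{jm}$. Fix a possible value $h$ of $h_{j-1}$. For $I\in\mathcal I_j$, consider the plate
$$R_{h,I}=\{(x,t):x\in I,\ F(x)+h(x)<t\le F(x)+h(x)+a\varphi_I(x)\}.$$
These plates are disjoint and have volume $v_j=a\|\varphi\|_1M_j^{-2}$. Since $M_J^2\le\sqrt\lambda$, we have $\lambda v_j\ge1$ for all $j\le J$ when $\lambda$ is large.

Call a plate *heavy* if $\nu(R_{h,I})\ge\sqrt{\lambda v_j}$. A Poisson variable of mean $v\ge1$ is at least $v+\sqrt v$ with probability at least an absolute constant $c_0>0$. At least $M_j/2$ cubes are free for $h$, and the counts in their plates are independent. By Chernoff's bound, the probability that fewer than $c_0M_j/4$ free cubes have heavy plates is at most $\exp(-c_0M_j/16)$.

The number of possible values of $h_{j-1}$ is at most
$$2^{M_1+\dots+M_{j-1}}\le\exp(2b^{-m}M_j).$$
Fix $b$ so that $2b^{-m}\le c_0/32$ and $\sum_{j\ge1}\exp(-c_0M_j/32)\le\frac12$. Then, with probability at least $\frac12$, there are at least $c_0M_j/4$ free cubes with heavy plates for every $j\le J$ and every possible $h_{j-1}$.

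On this event, let $\mathcal E_j$ consist of exactly those cubes at each step. The set $A_{h_j}$ is the disjoint union of $A_{h_{j-1}}$ and the selected plates. Hence
$$\nu(A_{h_J})-\nu(A_{h_0})\ge\sum_{j=1}^J\frac{c_0}4M_j\sqrt{\lambda v_j}=\frac{c_0}4J\sqrt{\lambda a\|\varphi\|_1}\asymp\sqrt\lambda\,J^{3/4}.$$
One of the two sets has the required discrepancy. ∎

### 3.3. Functions

Let $\Phi(x)=\frac18|x|^2$ on $Q_4$.

**Proposition 3.3.** *There is $c_1>0$ such that, for large $n$, some random function $f^*\in\mathcal F_4(1)$ satisfies*
$$\|f^*-\Phi\|_\infty\le n^{-1/3},\qquad \mathbb E\,G(f^*)\ge c_1\sqrt{n\log n}.$$

*Proof.* Take $m=4$, $s=b=2$, $\eta=\frac14$, $j_0=\lceil\frac16\log_2n\rceil$ and $J=\lfloor\frac14\log_2n\rfloor-j_0$. For $I\in\mathcal I_j$ with $16^j\le n$, the variable $G(\varphi_I)$ is symmetric, with standard deviation $\tau_j=\sqrt n\,16^{-j}\|\varphi\|_2$. Moreover,
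$$\mathbb E\,G(\varphi_I)^4\le3\tau_j^4+3n\,16^{-3j}\|\varphi\|_4^4\lesssim\tau_j^4.$$
Hölder's inequality gives $\mathbb E\,G(\varphi_I)_+\ge c_2\tau_j$ for a constant $c_2\in(0,1)$.

Apply Lemma 3.1 with $\theta=c_2^2/4$, and let $\mathcal E_j$ consist of the free cubes with $G(\varphi_I)>0$. By the Cauchy–Schwarz inequality,
$$\frac1aG(h_j-h_{j-1})\ge\sum_{I\in\mathcal I_j}G(\varphi_I)_+-(\theta16^j)^{1/2}\Bigl(\sum_{I\in\mathcal I_j}G(\varphi_I)^2\Bigr)^{1/2}.$$
The mean of the right side is at least $(c_2-\sqrt\theta)16^j\tau_j\gtrsim\sqrt n$.

Put $f^*=\Phi+h_{j_0+J}$. By Lemma 3.1, it lies in $\mathcal F_4(1)$ and is within $4^{-j_0}\le n^{-1/3}$ of $\Phi$. Since $\mathbb E\,G(\Phi)=0$, we obtain $\mathbb E\,G(f^*)\gtrsim aJ\sqrt n\asymp\sqrt{n\log n}$. ∎

## 4. Construction of square-summable approximations

By (2.1), about $2^{jm}$ bits describe a function to accuracy $2^{-js}$. We now show that no single function needs the whole of this error at every scale: the normalized $L^2$ errors can be made square-summable.

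### 4.1. Sobolev balls

**Lemma 4.1.** *Let $Q'\subset\mathbb R^m$ be a cube and $s\ge1$ an integer. There are finite sets $\mathcal U_j\subset L^2(Q')$ with $\log\#\mathcal U_j\lesssim2^{jm}$ such that*
$$\sum_{j\ge0}\bigl(2^{js}\operatorname{dist}_{L^2}(u,\mathcal U_j)\bigr)^2\lesssim1\qquad\text{whenever }\|u\|_{H^s(Q')}\le1.$$

*Proof.* Extend $u$, with comparable norm, to a periodic function on a larger cube. Write $u=\sum_{i\ge0}u_i$ in dyadic Fourier blocks. The block $u_i$ lies in a fixed space of dimension $O(2^{im})$, and $a_i=2^{is}\|u_i\|_2$ satisfies $\sum a_i^2\lesssim1$.

Let $\tilde a_i$ be the least positive multiple of $2^{-i}$ with $\tilde a_i\ge a_i$. It takes $O(2^i)$ possible values, and $\sum\tilde a_i^2\lesssim1$.

For $\varepsilon\le1$, a ball of radius $r$ in dimension $D$ has an $\varepsilon r$-net with at most $(3/\varepsilon)^D$ points. For each $i\le j$, approximate $u_i$ from a fixed such net, with $r=2^{-is}\tilde a_i$ and $\varepsilon=2^{-(s+1)(j-i)}$. Let $\mathcal U_j$ consist of all possible sums of these approximants. Then
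$$\log\#\mathcal U_j\lesssim\sum_{i\le j}2^{im}(1+j-i)\lesssim2^{jm},\qquad 2^{js}\operatorname{dist}(u,\mathcal U_j)\le\sum_{i\ge0}2^{-|i-j|}\tilde a_i.$$
Young's convolution inequality completes the proof. ∎

### 4.2. Convex functions

For $f\in\mathcal F_m(\Lambda)$, the Moreau envelope is
$$Mf(y)=\min_{x\in Q_m}\bigl(f(x)+\tfrac12|x-y|^2\bigr),\qquad y\in\mathbb R^m.$$
We use the following classical facts [20]. The minimizer $\pi_f(y)$ is unique, and $\pi_f(x+v)=x$ for every subgradient $v$ of $f$ at $x$. The function $Mf$ is $C^1$, and both $\pi_f$ and $\nabla Mf=\mathrm{id}-\pi_f$ are $1$-Lipschitz.

**Lemma 4.2.** *Let $Q'=[-\Lambda,1+\Lambda]^m$. For $f,g\in\mathcal F_m(\Lambda)$,*
$$\|Mf\|_{H^2(Q')}\lesssim1,\qquad \|f-g\|_{L^2(Q_m)}\le\|Mf-Mg\|_{L^2(Q')}.$$

*Proof.* The first bound follows from the facts just recalled.

Every interior point $x$ of $Q_m$ has a subgradient of length at most $\Lambda$, so $x=\pi_f(y)$ for some $y\in Q'$. Using $x$ as a competitor in the definition of $Mg(y)$ gives
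$$f(x)-g(x)\le Mf(y)-Mg(y).$$
Consequently, for $t>0$,
$$\{x\in\operatorname{int}Q_m:f-g>t\}\subset\pi_f\bigl(\{y\in Q':Mf-Mg>t\}\bigr).$$
A $1$-Lipschitz map of $\mathbb R^m$ does not increase volume. Exchange $f$ and $g$, add the two resulting volume inequalities, and integrate against $2t\,dt$. ∎

**Proposition 4.3.** *Let $\mathcal F$ be $\mathcal H_m(\Lambda)$ or $\mathcal F_m(\Lambda)$, with smoothness index $s$. There are sets $\mathcal N_j\subset\mathcal F$ with $\log\#\mathcal N_j\lesssim2^{jm}$ such that every $f\in\mathcal F$ has approximants $f_j\in\mathcal N_j$ satisfying*
$$\|f-f_j\|_\infty\le2^{-js},\qquad\sum_{j\ge0}\bigl(2^{js}\|f-f_j\|_2\bigr)^2\lesssim1.$$

*Proof.* Let $T$ be the identity in the smooth case and $M$ in the convex case. Then $T$ maps $\mathcal F$ into a ball of $H^s$ on a cube, and it does not decrease $L^2$ distances. Take the sets $\mathcal U_j$ of Lemma 4.1, scaled to this ball.

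For each cell $E$ in (2.1) and each $v\in\mathcal U_j$, choose $g_{E,v}\in E$ with
$$\|Tg_{E,v}-v\|_2\le\inf_{g\in E}\|Tg-v\|_2+2^{-j(s+1)}.$$
These functions form $\mathcal N_j$. Given $f$, put $f_j=g_{E,v}$, where $E$ is the cell of $f$ and $v$ is nearest to $Tf$. The uniform bound is immediate, and
$$\|f-f_j\|_2\le\|Tf-Tf_j\|_2\le2\operatorname{dist}(Tf,\mathcal U_j)+2^{-j(s+1)}.$$
Lemma 4.1 now gives the second bound. ∎

## 5. Sharp rates in the critical dimensions

### 5.1. Main results

Put $r_n=\sqrt n\,(\log n)^{3/4}$.

**Theorem 5.1.** *Let $P$ be a probability measure on $\mathbb R^3$, and let $\Delta_n=\Delta_n(\mathcal K)$.*

1. *If $P$ has a nonzero absolutely continuous part, then $\mathbb E\Delta_n\ge c_Pr_n$ for some $c_P>0$ and all large $n$. Moreover, $\Delta_n/\mathbb E\Delta_n\to1$ almost surely.*
2. *If $P$ has a density $p$ with $\sum_{z\in\mathbb Z^3}\|p\|_{L^\infty(z+Q_3)}^{1/2}<\infty$, then $\mathbb E\Delta_n\le C_Pr_n$ for $n\ge2$.*
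3. *There are absolute constants $c,C>0$ such that $cr_n\le\mathbb E\Delta_n\le Cr_n$ for every log-concave density and every $n\ge2$.*

The last case includes Gaussian distributions and the uniform distribution on any convex body. The next result covers the remaining borderline classes of [10]. Its case $m=1$ is the known planar theorem.

**Theorem 5.2.** *Let $m\ge1$ and $\Lambda>0$, and let $P$ be uniform on $Q_{m+1}$. Then $\Delta_n=\Delta_n(\mathcal S_m(\Lambda))$ satisfies $\mathbb E\Delta_n\asymp r_n$ for $n\ge2$, and $\Delta_n/\mathbb E\Delta_n\to1$ almost surely.*

Now suppose we observe $Y_i=f_\circ(X_i)+\xi_i$ for $1\le i\le n$, where $f_\circ\in\mathcal F_4(1)$ and $X_i,\xi_i$ are as at the end of Section 2. Let $\hat f$ be any measurable minimizer of $\sum_i(Y_i-f(X_i))^2$ over $\mathcal F_4(1)$. The minimax squared $L^2$ risk in this model has order $n^{-1/2}$; see [16].

**Theorem 5.3.** *As $n\to\infty$,*
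$$\sup_{f_\circ\in\mathcal F_4(1)}\mathbb E\|\hat f-f_\circ\|_2^2\asymp\Bigl(\frac{\log n}n\Bigr)^{1/2}.$$

### 5.2. General organization of the proofs

For the upper bounds, we telescope along the approximations of Proposition 4.3 and estimate all increments at once by Lemma A.1. If $e_j$ is the normalized error at scale $j$, that scale costs about $\sqrt{ne_j}$ for sets and $\sqrt n\,e_j$ for functions. The condition $\sum e_j^2\lesssim1$ then gives the exponents $3/4$ and $1/2$.

The lower bounds in Theorems 5.1 and 5.2 come from Theorem 3.2. For Theorem 5.3, Proposition 3.3 forces $\hat f$ to correlate strongly with the noise. We show that no convex function very close to a suitable piecewise affine $f_\circ$ can do so.

## 6. Proofs of Theorems 5.1 and 5.2

### 6.1. The uniform distribution

Let $\mathcal A$ be $\mathcal S_m(\Lambda)$, or the class of compact convex subsets of $Q_3$, in which case $m=2$. We claim that there are families $\mathcal A_j$ of subsets of $Q_{m+1}$ with $\log\#\mathcal A_j\lesssim2^{jm}$ and the following property. Every $A\in\mathcal A$ has approximants $A_j,A_j^-,A_j^+\in\mathcal A_j$ such that
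$$A_j^-\subset A\subset A_j^+,\qquad|A_j^+\setminus A_j^-|\lesssim2^{-jm},\qquad\sum_je_j^2\lesssim1,\quad\text{where }e_j=2^{jm}|A\triangle A_j|.\tag{6.1}$$

For $\mathcal S_m(\Lambda)$, take the subgraphs of $f_j$ and $f_j\pm2^{-jm}$ from Proposition 4.3, and use $|A\triangle A_j|\le\|f-f_j\|_2$.

For a nonempty convex set $A$, divide the normal directions into six pyramids, like the frequency pyramids of [17], according to the position and sign of a coordinate of largest modulus. Then $A$ is the intersection of six sets, each cut out of $Q_3$ by the supporting half-spaces with normals in one pyramid. Let $\sigma_A$ be the support function of $A$. The pyramid around $(0,0,-1)$ gives the epigraph of
$$f(x)=\max_{\omega\in[-1,1]^2}\bigl(\langle\omega,x\rangle-\sigma_A(\omega,-1)\bigr),\qquad x\in Q_2,$$
and $f\in\mathcal F_2(5)$. The other five sets have the same form after a symmetry of the cube. Approximate each by Proposition 4.3, with $m=s=2$, and intersect the six approximants. Both the errors and the logarithms of the cardinalities are subadditive under this operation. This proves (6.1).

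Let $\lambda\ge2$, and let $J\ge1$ be minimal with $2^{Jm}\ge\sqrt\lambda$. Apply Lemma A.1 to
$$\mathcal G_0=\{\chi_B:B\in\mathcal A_0\},\qquad\mathcal G_j=\{\chi_B-\chi_{B'}:B\in\mathcal A_j,\ B'\in\mathcal A_{j-1}\}.$$
Telescope along $A_0,A_1,\dots,A_{J-1},A_J^\pm$. For $1\le j<J$, the $j$th increment has squared $L^2$ norm $\lesssim2^{-jm}(e_j+e_{j-1})$. The last has squared norm $\lesssim2^{-Jm}$. All increments are bounded by $1$. Hence
$$|\nu(A_J^\pm)|\lesssim Z\Bigl(\sqrt\lambda+\sqrt\lambda\sum_{j<J}e_j^{1/2}+2^{Jm}\Bigr)\lesssim Z\sqrt\lambda\,J^{3/4},$$
because $\sum_{j<J}e_j^{1/2}\le J^{3/4}(\sum_je_j^2)^{1/4}$. The inclusions in (6.1) give
$$|\nu(A)|\le\max_\pm|\nu(A_J^\pm)|+\lambda|A_J^+\setminus A_J^-|,$$
and the last term is $O(\sqrt\lambda)$. For $\lambda<2$ we have trivially $\mathcal D_\lambda\le2\lambda$. Altogether,
$$\mathcal D_\lambda(\mathcal A)\lesssim\sqrt\lambda\,\bigl(\log(2+\lambda)\bigr)^{3/4}\qquad(\lambda>0).\tag{6.2}$$
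Together with Theorem 3.2 and (2.2), this proves $\mathbb E\Delta_n\asymp r_n$ for the uniform distribution and large $n$. The finitely many remaining values of $n$ affect only the constants.

### 6.2. General distributions

Here $\mathcal A=\mathcal K$, which is invariant under invertible affine maps.

*Upper bound.* Put $p_z=\|p\|_{L^\infty(z+Q_3)}$. The $p_z$ are bounded, so (2.2) and (6.2) give
$$\mathcal D(nP)\le\sum_z\mathcal D_{np_z}(\mathcal K)\lesssim\sum_z\sqrt{np_z}\,\bigl(\log(2+np_z)\bigr)^{3/4}\le C_Pr_n.$$

*Lower bound.* Choose a Borel function $w:\mathbb R^3\to[0,1]$, supported in a ball $B$, with $\int w>0$ and $w\,dx\le P$. Put $V=B-Q_3$ and $w_v=w(\cdot+v)$. Let $\nu$ be the centered Poisson process of intensity $n$ on $Q_3$. Since $\int_Vw_v(x)\,dv=\int w$ for every $x\in Q_3$,
$$\Bigl(\int w\Bigr)\sup_{K\in\mathcal K}|\nu(K)|\le\int_V\sup_{K\in\mathcal K}|\nu(w_v\chi_K)|\,dv.$$

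Fix $v$, and keep each Poisson point $x$ independently with probability $w_v(x)$. The thinned process is Poisson, and its intensity is dominated by a translate of $nP$. Given the original points, its centered count in $K$ has mean $\nu(w_v\chi_K)$. By Jensen's inequality and (2.2), the integrand above has mean at most $\mathcal D(nP)$. Therefore
$$\mathcal D(nP)\ge|V|^{-1}\Bigl(\int w\Bigr)\mathcal D_n(\mathcal K)\ge c_Pr_n.$$
Both bounds pass to $\mathbb E\Delta_n$ by (2.2).

*Log-concave densities.* We may assume that $p$ has mean zero and identity covariance. Such a density satisfies $p(x)\le Ce^{-c|x|}$ everywhere and $p\ge c$ on $\{|x|\le c\}$, with absolute constants [13]. The two preceding arguments therefore give absolute constants. For bounded $n$, the set $\{X_1\}$ shows that $\Delta_n\ge1$.

*Almost sure convergence.* In both theorems, moving one sample point changes $\Delta_n$ by at most $1$. The bounded differences inequality [6] gives
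$$\mathbb P\bigl(|\Delta_n-\mathbb E\Delta_n|>\sqrt{n\log n}\bigr)\le2n^{-2}.$$
Since $\sqrt{n\log n}=o(r_n)$, the Borel–Cantelli lemma completes both proofs. ∎

## 7. Proof of Theorem 5.3

Write $\mathcal F=\mathcal F_4(1)$ and $W=\sup_{f\in\mathcal F}|G(f)|$.

### 7.1. The upper bound

Take the approximants of Proposition 4.3, with $m=4$ and $s=2$, and put $e_j=4^j\|f-f_j\|_2$. Let $J\ge1$ be minimal with $4^J\ge\sqrt n$. Apply Lemma A.1 to $\mathcal N_0$ and to the difference sets $\mathcal N_j-\mathcal N_{j-1}$. This gives
$$|G(f_J)|\lesssim Z\Bigl(\sqrt n+\sqrt n\sum_{j\le J}e_j+\sum_{j\le J}16^j4^{-j}\Bigr)\lesssim Z\sqrt{nJ}.$$
Also, $|G(f-f_J)|\le n^{-1/2}\sum_i|\xi_i|$. Thus, for all $n\ge1$,
$$\mathbb EW^2\lesssim n\log(n+1).\tag{7.1}$$

By the definition of $\hat f$,
$$\sum_i(\hat f-f_\circ)^2(X_i)\le2G(\hat f-f_\circ)\le4W.$$
The map $t\mapsto t^2$ is $4$-Lipschitz on $[-2,2]$. Symmetrization, the contraction principle, and the comparison of Rademacher with Gaussian averages [18, Chapters 4 and 6] therefore give
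$$\mathbb E\sup_{f\in\mathcal F}\Bigl|\sum_i(f-f_\circ)^2(X_i)-n\|f-f_\circ\|_2^2\Bigr|\lesssim\mathbb EW.$$
Hence $\mathbb E\|\hat f-f_\circ\|_2^2\lesssim\mathbb EW/n\lesssim\sqrt{\log n/n}$.

### 7.2. Analysis near a piecewise affine function

Let $\Phi_k$ be obtained from $\Phi(x)=\sum_ix_i^2/8$ by replacing each summand with its linear interpolant at the knots $0,1/k,\dots,1$. Then $\Phi_k\in\mathcal F$ and $\|\Phi_k-\Phi\|_\infty\le k^{-2}/8$. On each mesh cube $I$ of side $1/k$, the function $\Phi_k$ equals an affine function $\ell_I$. On the concentric triple $3I$, we have $|\Phi_k-\ell_I|\lesssim k^{-2}$.

**Lemma 7.1.** *For every $\varepsilon>0$ there are $\rho>0$ and $k_0$ such that, for $k\ge k_0$ and $n\ge2$,*
$$\mathbb E\sup\bigl\{|G(f-\Phi_k)|:f\in\mathcal F,\ \|f-\Phi_k\|_2\le\rho k^{-2}\bigr\}\le\varepsilon\sqrt{n\log n}.$$

*Proof.* For an axis-parallel box $S\subset Q_4$, define $W_S$ like $W$, using only the sample points in $S$ and rescaling $S$ to $Q_4$. Conditioning on the number of these points, (7.1) gives
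$$\mathbb EW_S^2\lesssim n|S|\log n.\tag{7.2}$$
If $g$ is convex and Lipschitz on $S$, and all sides of $S$ are at most $l$, then
$$|G(g\chi_S)|\le W_S\bigl(\|g\|_{L^\infty(S)}+l\operatorname{Lip}_Sg\bigr).\tag{7.3}$$
We also use the standard interior estimate [12, §6.3]. If $g$ is convex on a cube $I$ of side $l$, and $I'$ is the concentric cube of side $(1-\delta)l$, then
$$\|g\|_{L^\infty(I')}+l\operatorname{Lip}_{I'}g\le C_\delta\Bigl(\frac1{|I|}\int_Ig^2\Bigr)^{1/2}.\tag{7.4}$$

Let $\rho,\delta\in(0,1)$, and let $g=f-\Phi_k$ with $f$ as in the statement. For each mesh cube put $q_I=(|I|^{-1}\int_Ig^2)^{1/2}$, so that $\sum_Iq_I^2\le\rho^2$. We split $Q_4$ into three kinds of boxes and bound the mean of the supremum of each contribution to $G(g)$.

*Case 1: the boundary layer.* Split $Q_4\setminus[1/k,1-1/k]^4$ into eight boxes of volume at most $1/k$. Apply (7.3) to $f$ and $\Phi_k$ separately. By (7.2), the contribution is $\lesssim k^{-1/2}\sqrt{n\log n}$.

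*Case 2: the cores.* In each remaining mesh cube $I$, let $I'$ be the concentric cube of side $(1-\delta)/k$. Since $g$ is convex on $I$, (7.3) and (7.4) give
$$\sum_I|G(g\chi_{I'})|\le C_\delta\sum_Iq_IW_{I'}\le C_\delta\rho\Bigl(\sum_IW_{I'}^2\Bigr)^{1/2}.$$
By (7.2), the contribution is $\lesssim C_\delta\rho\sqrt{n\log n}$.

*Case 3: the rims.* Split each $I\setminus I'$ into eight boxes. The total volume of all these boxes is at most $4\delta$. The function $f-\ell_I$ is convex on $3I\subset Q_4$ and equals $g$ on $I$. Applying (7.4) to the pair $I\subset3I$ gives
$$\|g\|_{L^\infty(I)}+k^{-1}\operatorname{Lip}_Ig\lesssim t_I:=k^{-2}+\Bigl(\sum_{\tilde I\subset3I}q_{\tilde I}^2\Bigr)^{1/2},$$
with a constant independent of $\delta$. There are $k^4$ mesh cubes, so $\sum_It_I^2\lesssim1$. By (7.3), the Cauchy–Schwarz inequality and (7.2), the contribution is $\lesssim\sqrt{\delta\,n\log n}$.

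The total is $\lesssim(k^{-1/2}+C_\delta\rho+\sqrt\delta)\sqrt{n\log n}$. Choose first $\delta$, then $\rho$ and $k_0$. ∎

### 7.3. The lower bound

Let $c_1$ and $f^*$ be as in Proposition 3.3. Take $f_\circ=\Phi_k$ with
$$k=\bigl\lceil c_1^{-1/4}(n/\log n)^{1/8}\bigr\rceil.$$
Then $nk^{-4}\le c_1\sqrt{n\log n}$, and $\|f^*-\Phi_k\|_\infty\le k^{-2}$ for large $n$. Comparing the residual sums of squares of $\hat f$ and $f^*$ gives
$$2G(\hat f-\Phi_k)\ge2G(f^*-\Phi_k)-nk^{-4}.$$
Since $\mathbb E\,G(\Phi_k)=0$, it follows that $\mathbb E\,G(\hat f-\Phi_k)\ge\frac12c_1\sqrt{n\log n}$.

Apply Lemma 7.1 with $\varepsilon=c_1/4$, and let $E$ be the event $\|\hat f-\Phi_k\|_2>\rho k^{-2}$. Using the lemma off $E$ and the bound $2W$ on $E$, we get
$$\tfrac12c_1\sqrt{n\log n}\le\tfrac14c_1\sqrt{n\log n}+2(\mathbb EW^2)^{1/2}\,\mathbb P(E)^{1/2}.$$
By (7.1), $\mathbb P(E)\gtrsim1$. Therefore
$$\mathbb E\|\hat f-\Phi_k\|_2^2\ge\rho^2k^{-4}\,\mathbb P(E)\gtrsim\sqrt{\log n/n}.\qquad∎$$

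## 8. Extensions

### 8.1. Piecewise smooth boundaries

Property (6.1) is preserved under complements, and under unions and intersections of a bounded number of sets. The upper bound (6.2) therefore holds for all subsets of $Q_3$ built in this way from convex sets and members of $\mathcal S_2(\Lambda)$. Edges and corners formed by such pieces do not change the rate. The same phenomenon occurs for sparse approximation in [17].

### 8.2. Open questions

We have not shown that $\mathbb E\Delta_n/r_n$ converges. Affine invariance suggests that, for the uniform distribution on a convex body of volume one, a limit should be proportional to the largest affine surface area of a convex subset.

Our lower bounds concern random samples. For the best possible $n$-point set in $Q_3$, Theorem 5.1 and Schmidt's bound place the isotropic discrepancy between constant multiples of $n^{-1/2}$ and $n^{-1/2}(\log n)^{3/4}$. We do not determine its exact order. The planar bounds of [3, 22] for optimal point sets also leave a logarithmic gap.

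## Appendix A. Estimates

**Lemma A.1.** *Let $\nu$ be the centered Poisson process of intensity $\lambda$ on a unit cube, or let $\nu=G$ and $\lambda=n$. For $j\ge0$, let $\mathcal G_j$ be a finite set of bounded measurable functions with $\log\#\mathcal G_j\le C_02^{jm}$. There is a random variable $Z$, with $\mathbb EZ^2$ bounded in terms of $C_0$ only, such that almost surely*
$$|\nu(g)|\le Z\Bigl(\sqrt{\lambda2^{jm}}\,\|g\|_2+2^{jm}\|g\|_\infty\Bigr)\qquad(j\ge0,\ g\in\mathcal G_j).$$

*Proof.* In the two cases, $\log\mathbb Ee^{t\nu(g)}$ equals $\lambda\int(e^{tg}-1-tg)$ and $n\log\int e^{t^2g^2/2}$, respectively. Both are at most $\lambda t^2\|g\|_2^2$ when $|t|\,\|g\|_\infty\le1$. Markov's inequality gives, for $x>0$,
$$\mathbb P\Bigl(|\nu(g)|>2\sqrt{\lambda x}\,\|g\|_2+2x\|g\|_\infty\Bigr)\le2e^{-x}.$$
Take $x=(C_0+u)2^{jm}$ with $u\ge1$, and sum over all $j$ and $g\in\mathcal G_j$. The smallest admissible $Z$ satisfies
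$$\mathbb P\bigl(Z>2(C_0+u)\bigr)\le2\sum_{j\ge0}e^{-u2^{jm}}\le4e^{-u}.\qquad∎$$
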